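\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\newcommand{\QED}{\mbox{}\hfill\rule{5.6pt}{6pt}\medskip\par}
\newenvironment{Proof}{\noindent{\bfseries Proof. }}{\QED}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\spec}{\operatorname{spec}}
\newcommand{\meas}{\operatorname{meas}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

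\title{Modified energy without CFL condition for standard splitting methods applied to the linear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the standard split-step Fourier methods, of any order, for the linear Schr\"odinger equation on a torus of any dimension, with a smooth potential of any size. For all small step sizes outside an exceptional set, we prove that the numerical flow is the exact flow of a modified Hamiltonian, which differs from the original one by a small operator of lower order. All Sobolev norms of the numerical solution stay bounded, and the energy is conserved to the order of the method, for all times. No CFL condition is imposed: the exceptional set and the constants are the same for all space grids. The exceptional step sizes below $\tau$ have measure $O(\tau^r)$ for every $r$, and exponentially small measure if the potential is analytic. The proof also gives pure point spectrum and bounded Sobolev norms for the weakly kicked quantum rotor in every dimension, for most periods.\\[2ex]
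{\bf MSC numbers}: 65P10, 37M15, 35Q41, 81Q10\\[2ex]
{\bf Keywords}: Schr\"odinger equation, Splitting integrators, Backward error analysis, Numerical resonances, Localization.
\end{abstract}

\section{Introduction}

This work deals with the time integration of the linear Schr\"odinger equation
\begin{equation}\label{E1}
\partial_t u = iHu,\qquad H=-\Delta+V(x),\qquad u(0)=u^0,
\end{equation}
on the torus $\T^d=(\R/2\pi\Z)^d$, where $V$ is smooth and real. The flow $\exp(itH)$ conserves the energy $\langle u|H|u\rangle$ and is bounded on every Sobolev space, uniformly in $t$. A standard splitting method with step size $h$ replaces $\exp(ihH)$ by
\begin{equation}\label{Esplit}
U(h)=\prod_{j=1}^{\sigma}\exp(ib_jhV)\exp(-ia_jh\Delta),\qquad a_j,b_j\in\R,\quad \sum_ja_j=\sum_jb_j=1 .
\end{equation}
It has order $p\geq1$ if $U(h)=\exp(ihH)+O(h^{p+1})$ as a formal series in the noncommuting variables $\Delta$ and $V$. This class contains the Lie and Strang schemes and all their compositions. The question of backward error analysis (see \cite{HLW}) is whether
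\begin{equation}\label{Ebea}
U(h)=\exp(ihS(h))
\end{equation}
for a self-adjoint operator $S(h)$ close to $H$, and whether $u^n=U(h)^nu^0$ keeps its energy and its regularity as $n\to\infty$.

The obstacle is that the scheme sees the frequencies $h|k|^2$ only modulo $2\pi$. When $h/\pi$ is rational, the energy may tend to infinity, see {\sc Faou \& J\'ez\'equel} \cite{FJ}. The known positive results avoid this difficulty in one of three ways.

The first is to take a small potential. Under a non-resonance condition on $h$, {\sc Dujardin \& Faou} \cite{DuF} and {\sc Castella \& Dujardin} \cite{CD} then control the regularity of $u^n$ over very long, but finite, times. The second is to change the scheme. {\sc Debussche \& Faou} \cite{DeF} replace $\exp(-ih\Delta)$ by its midpoint approximation and obtain \eqref{Ebea} for potentials of any size. Their operator $S(h)$ is bounded, and it controls the $H^1$ norm of the modes $|k|\leq h^{-1/2}$ only. They point out that resonances prevent their result from holding for the exact splitting, and they ask for methods of higher order with a modified energy. The third way is to use $K$ modes in each direction, with a CFL condition $hK^2\leq C$, see {\sc Faou} \cite[Chap.~V]{F12}. Such conditions are also the basis of the nonlinear theory of {\sc Faou \& Gr\'ebert} \cite{FG} and {\sc Faou, Maierhofer \& Schratz} \cite{FMS}.

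We show here that all three restrictions can be dropped, at the price of excluding a very small set of step sizes. For every method \eqref{Esplit}, every dimension and every smooth potential, \eqref{Ebea} holds with
$$
\|(S(h)-H)u\|_{L^2}\leq Ch^p\|u\|_{H^{p+1+\eps}},\qquad\mbox{and}\qquad \sup_{n}\|u^n\|_{H^s}\leq C_s\|u^0\|_{H^s}\quad (s\geq0).
$$
The same holds after discretization in space, with constants and exceptional set independent of the grid. The situation on $\R^d$ is different: for compactly supported potentials, {\sc Bal} \cite{Bal} shows that the Lie and Strang schemes lose all bound states, for every $h$.

For infinite times the problem is one of Anderson localization in Fourier space. Indeed, the Lie scheme is the propagator of a quantum kicked rotor \cite{FGP}. For $d=1$, {\sc Bourgain} \cite{Bou02} proved localization for the rotor with weak kicks, and {\sc Shi \& Wen} \cite{SW} recently treated a related one-dimensional model at all couplings. We know of no such result for $d\geq2$, where resonant modes could form long chains in the lattice. Moreover, the numerical problem requires estimates that are uniform as $h\to0$, and in this limit the kick $hV$ is not small compared with the gaps between the phases $h|k|^2$.

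We use a multi-scale induction, a method which goes back to {\sc Fr\"ohlich \& Spencer} \cite{FS}. The main step is to show that, at each scale, every mode is surrounded by an annulus without resonances. The idea of obtaining such annuli by semi-algebraic elimination along sites of rapidly increasing size is due to {\sc Bourgain} \cite{Bou07}, see also {\sc Jitomirskaya, Liu \& Shi} \cite{JLS}. These works concern quasi-periodic operators, with a free frequency for each lattice direction. Here $h$ is the only parameter. Our elimination argument rests on the fact that, at distance $R$ from a given mode, the local eigenvalues move at speed $R^2$ with $h$, but only at speed $R$ with the other phases. The induction is started by an arithmetic lemma valid for {\em all} small $h$, in the spirit of the separation of lattice points near spheres used in \cite{Bou99}. The modified energy is then obtained by averaging $H$ along the numerical flow.

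The results are stated in Section \ref{S2}. Sections \ref{S3}--\ref{S5} prove the localization estimate, from which Sections \ref{S6} and \ref{S7} derive the Sobolev bounds and the modified energy. The last section treats the kicked rotor.

\section{Statement of the results}\label{S2}

We treat the semi-discrete and fully discrete schemes together. For $K\in\{2,3,\ldots\}$ let $\Gamma=(\Z/K\Z)^d$, and for $K=\infty$ let $\Gamma=\Z^d$. For $k\in\Gamma$, we write $|k|$ for the smallest Euclidean norm of a representative; it satisfies the triangle inequality. A function is identified with its Fourier coefficients $u=(u_k)_{k\in\Gamma}$, the canonical basis is $(e_k)$, and the norms of $H^s$ and $L^2$ are
$$
\|u\|_s^2=\sum_{k\in\Gamma}(1+|k|^2)^s|u_k|^2,\qquad \|u\|=\|u\|_0 .
$$
If $V(x)=\sum_{m\in\Z^d}V_me^{im\cdot x}$, we set
$$
(-\Delta u)_k=|k|^2u_k,\qquad (Vu)_k=\sum_{m\in\Z^d}V_mu_{k-m},\qquad H=-\Delta+V .
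$$
For finite $K$, the operator $V$ is the multiplication by the values of the potential on the uniform grid with $K^d$ points, so \eqref{Esplit} is the usual split-step Fourier method, aliasing included. We write $\langle u|T|u\rangle=(u,Tu)$ and $\ad_H(T)=[H,T]=HT-TH$.

We fix $d\geq1$, $V\in C^\infty(\T^d,\R)$ and a method \eqref{Esplit} of order $p$. Constants may depend on these data and on the exponents $\eps$, $\theta$ below, but never on $h$, $K$ or $n$. We call a measurable set $\Ec\subset(0,\infty)$ {\em negligible} if for every $r\geq1$ there is $C_r$ such that
$$
\meas(\Ec\cap(0,\tau))\leq C_r\tau^r\qquad\mbox{for all }\tau>0 .
$$
We say that $V$ is Gevrey if $|V_m|\leq C\exp(-2|m|^\gamma)$ for some $\gamma\in(0,1)$. Analytic potentials have this property.

\begin{theorem}\label{T1}
Let $\eps\in(0,1)$. There exist $h_0>0$ and a negligible set $\Ec$ such that the following holds for all $h\in(0,h_0)\setminus\Ec$ and all $K\leq\infty$.

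{\rm (i)} There is a self-adjoint operator $S(h)$, with domain $H^2$ and compact resolvent, such that $U(h)=\exp(ihS(h))$ and, for smooth $u$,
\begin{equation}\label{ES}
\|(S(h)-H)u\|\leq Ch^\beta\|u\|_{1+\beta+\eps},\qquad 0\leq\beta\leq p .
\end{equation}

{\rm (ii)} For all $s\geq0$, $u\in H^s$ and $n\in\Z$,
\begin{equation}\label{ESob}
\|U(h)^nu\|_s\leq C_s\|u\|_s .
\end{equation}
If $V$ is Gevrey, then $\meas(\Ec\cap(0,\tau))\leq C\exp(-\tau^{-c})$ for some $c>0$.
\end{theorem}

\begin{corollary}\label{C1}
Let $h$ be as in Theorem \ref{T1}, $u^0\in H^1$ and $u^n=U(h)^nu^0$. Then $\langle u^n|S(h)|u^n\rangle$ does not depend on $n$, and
\begin{equation}\label{Eenergy}
\sup_{n\in\Z}\big|\langle u^n|H|u^n\rangle-\langle u^0|H|u^0\rangle\big|\leq Ch^\beta\|u^0\|^2_{(1+\beta+\eps)/2},\qquad 0\leq\beta\leq p .
\end{equation}
\end{corollary}

Thus the energy error is $O(h^p)$ for all times if $u^0$ is smooth enough, and it is $O(h^{1-\eps})$ for any initial value of finite energy.

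These results rest on the following localization estimate: a Fourier mode never spreads beyond a thin spherical shell.

\begin{theorem}\label{T2}
Let $\theta\in(0,1/4]$. There exist $h_0>0$ and a negligible set $\Ec$ such that for all $h\in(0,h_0)\setminus\Ec$, $K\leq\infty$, $k,\ell\in\Gamma$ and $r\geq1$, with $R=h^{-1}+\max(|k|,|\ell|)$,
\begin{equation}\label{Eloc}
\big||k|-|\ell|\big|\geq R^\theta\quad\Longrightarrow\quad\sup_{n\in\Z}|(U(h)^n)_{k\ell}|\leq C_rR^{-r}.
\end{equation}
If $V$ is Gevrey, then $\meas(\Ec\cap(0,\tau))\leq C\exp(-\tau^{-c})$ for some $c>0$.
\end{theorem}

\begin{remark}
Some step sizes have to be excluded. Take the Lie scheme with $d=1$, $K=\infty$ and $V=\cos x$. For a dense set of rational values of $h/\pi$, the spectrum of $U(h)$ is continuous \cite{Gua}, so that both (i) and (ii) fail.
\end{remark}

\begin{remark}
The Sobolev index in \eqref{ES} is optimal up to $\eps$. In the same example let $k=\lfloor\pi/h\rfloor$. The phases $hk^2$ and $h(k+1)^2$ differ by $O(h)$ modulo $2\pi$. Expanding in powers of $V$ gives $|(U(h)^n)_{k+1,k}|=t/2+O(t^2)$ for $t=nh\leq1$. Hence $\|[H,U(h)^n]e_k\|\geq c/h$ for a suitable $n$. Since $[H,U(h)^n]=[H-S(h),U(h)^n]$, this and \eqref{ESob} rule out any index smaller than $1+\beta$.
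\end{remark}

\section{Local problems}\label{S3}

In view of Section \ref{S8}, we consider for $h\in[0,2\pi]$ the operator
\begin{equation}\label{EU}
U=\prod_{j=1}^\sigma\exp(ib_j\kappa V)\exp(-ia_jh\Delta),
\end{equation}
where either $\kappa=h$, or $\kappa\in(0,1]$ is a number independent of $h$. In the second case the constants of Sections \ref{S3}--\ref{S5} do not depend on $\kappa$.

We fix a weight $\omega=e^g$, where $g$ is continuous, concave and increasing on $[0,\infty)$, with
$$
g(0)=0,\qquad \lim_{t\to\infty}\frac{g(t)}{\log t}=\infty,\qquad \sum_{m\in\Z^d}\omega(|m|)|V_m|<\infty .
$$
If $V$ is Gevrey we take $g(t)=t^\gamma$. In general we take $\omega(t)=\prod_{j\geq1}(1+t/t_j)$, where $t_1\geq1$, $t_{j+1}\geq2t_j$ and $\sum_{|m|\geq t_j}(1+|m|)^j|V_m|\leq2^{-j}$; this works because $\omega(t)\leq e^2(1+t)^j$ for $t\leq t_{j+1}$. By concavity,
\begin{equation}\label{Econc}
\omega(L)\,\omega(L+t+t')\leq\omega(L+t)\,\omega(L+t'),\qquad L,t,t'\geq0 .
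\end{equation}
The case $L=0$ shows that $\|T\|_\omega=\sup_k\sum_\ell\omega(|k-\ell|)|T_{k\ell}|$ is an algebra norm. Diagonal unitary operators have norm one, and $\|V\|_\omega\leq C$. Hence there is $C_0\geq1$ such that
\begin{equation}\label{EC0}
\|U-e^{-ih\Delta}\|_\omega\leq C_0\kappa,\qquad \|U\|_\omega\leq C .
\end{equation}

We use the balls and annuli
$$
\Bc(k,N)=\{\ell\in\Gamma:|\ell-k|\leq N\},\qquad \Ac(k,R)=\{\ell\in\Gamma:R\leq|\ell-k|\leq5R\}.
$$
Let $U_{k,N}$ be the unitary matrix obtained by replacing $V$ and $\Delta$ in \eqref{EU} by their submatrices indexed by $\Bc(k,N)$. For $|z|=1$ we set
$$
\mu_N(k,z)=\dist(z,\spec U_{k,N}).
$$
This is the smallest singular value of $U_{k,N}-z$. In particular it is $1$-Lipschitz with respect to the matrix.

If $v$ is supported in $\Bc(k,N/2)$, then
\begin{equation}\label{Etrunc}
|(Uv)_\ell-(U_{k,N}v)_\ell|\leq\frac{C}{\omega(N/2)}\sup_m|v_m|,\qquad \ell\in\Bc(k,N).
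\end{equation}
Indeed, expanding the factors $\exp(ib_j\kappa V)$ writes $(Uv)_\ell$ as a sum over paths in $\Gamma$, and $(U_{k,N}v)_\ell$ is the sum over those which stay in $\Bc(k,N)$. The other paths have total length at least $N/2$. Their contribution is thus at most $\omega(N/2)^{-1}\exp(\sum_j\kappa|b_j|\|V\|_\omega)\sup|v_m|$.

Finally we describe the frequencies near a point $k$. Let $\Ic$ be the family of maps $\iota:\Z^d\to\Z^{2d}$ of the form
$$
\iota(m)=\big(m_1,\ldots,m_d,(2s_1m_1-c_1)_+,\ldots,(2s_dm_d-c_d)_+\big),
$$
where $s_i=\pm1$ and the $c_i\geq0$ are integers. We have $|\iota(m)|\leq3|m|$, and these maps have at most $(CR)^d$ different restrictions to $\{|m|\leq R\}$ for $R\geq1$. For all $K$ and $k\in\Gamma$ there are $\iota\in\Ic$ and $\zeta\in\R^{2d}$ such that
\begin{equation}\label{Ephase}
|k+m|^2=|k|^2+|m|^2+\zeta\cdot\iota(m)\qquad\mbox{for } m\in\Z^d,\ |m|<K/2 .
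\end{equation}
For $K=\infty$ take $\zeta=(2k,0)$. Otherwise represent $k$ with $|k_i|\leq K/2$, and take $s_ik_i=|k_i|$, $c_i=K-2|k_i|$ and $\zeta=(2k,-K,\ldots,-K)$.

\section{Elimination of resonant step sizes}\label{S4}

This section proves the following statement, in which nothing is assumed to be small.

\begin{proposition}\label{Pres}
There are an integer $A\geq d+2$ and a constant $C_1$ with the following property. For every sufficiently large integer $N$ there is a set $\Ec_N$, of measure at most $N^{-2}$, such that for all $h\in[0,2\pi]\setminus\Ec_N$, all $K$ and all $|z|=1$:

{\rm (i)} If $\rho\in\{1,\ldots,N\}$, $|k|,|\ell|\leq N$ and $||k|-|\ell||\geq C_1\rho$, then
$$\max\big(\mu_\rho(k,z),\mu_\rho(\ell,z)\big)\geq N^{-A}.$$

{\rm (ii)} For every $k\in\Gamma$ there is $R\in[N,N^A]$ such that $\mu_N(\ell,z)\geq N^{-A}$ for all $\ell\in\Ac(k,R)$.
\end{proposition}

Both assertions become weaker when $A$ increases. It is therefore enough to prove each of them separately, outside a set of measure $O(N^{-3})$.

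\subsection{Double resonances}

Assertion (i) is a transversality property of eigenvalue branches; see \cite{SW} for an argument of this type in dimension one. Assume first that $K\leq10N$ or $K=\infty$, and that $|k|\geq|\ell|+C_1\rho$ with $C_1\geq1$. The unitary matrices $e^{-ih|k|^2}U_{k,\rho}$ and $e^{-ih|\ell|^2}U_{\ell,\rho}$ are analytic in $h$. As $\sum a_j=1$, their derivatives have norm at most $C\rho|k|$. By analytic perturbation theory \cite[Chap.~II]{Kato}, the eigenvalues of $U_{k,\rho}$ and $U_{\ell,\rho}$ form analytic branches $e^{i\varphi(h)}$ and $e^{i\psi(h)}$, and
$$
\big|(\varphi-\psi)'-(|k|^2-|\ell|^2)\big|\leq C\rho|k| .
$$
Since $|k|^2-|\ell|^2\geq C_1\rho|k|$, we have $1\leq(\varphi-\psi)'\leq CN^2$ if $C_1$ is large. So the set of $h$ where $|e^{i\varphi}-e^{i\psi}|\leq4N^{-A}$ has measure at most $CN^{2-A}$. There are at most $CN^{4d+2}$ choices of $K,\rho,k,\ell,\varphi,\psi$. We take $A\geq4d+7$ and remove all these sets.

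If $10N<K<\infty$, the two matrices differ from those for $K=\infty$ only through coefficients $V_m$ with $|m|\geq N$, hence by at most $C/\omega(N)\leq N^{-A}$ in norm. In all cases the two spectra are at distance at least $2N^{-A}$, which proves (i).

\subsection{A lemma on semi-algebraic sets}

A subset of $\R^\nu$ has {\em complexity} at most $B\geq2$ if it is a Boolean combination of sign conditions on at most $B$ real polynomials of degree at most $B$. We use two classical facts.
\begin{itemize}
\item Quantifier elimination \cite[Theorem 14.16]{BPR}. A set defined from sets of complexity at most $B$ by a fixed first order formula has complexity at most $B^c$. The exponent $c$ depends only on the formula and on the number of variables.
\item If $Y\neq\emptyset$ is semi-algebraic, then $\dim(\overline Y\setminus Y)<\dim Y$, where $\dim\emptyset=-1$ \cite[Proposition 2.8.13]{BCR}.
\end{itemize}

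Let $X=[0,2\pi]^\nu$, with points $\xi=(h,q)$, $q\in[0,2\pi]^{\nu-1}$. Given $M\geq1$, we define a partial order by
$$
\xi\preceq\xi'\quad\Longleftrightarrow\quad|q'-q|\leq M(h'-h).
$$
A point $\xi$ of a set $Y\subset X$ is {\em terminal} if it is isolated in $\{\xi'\in Y:\xi\preceq\xi'\}$. Let $T_M(Y)\subset[0,2\pi]$ be the set of first coordinates of the terminal points. We say that $Z\subset X$ is {\em $(M,\delta)$-thin} if for each $(h,q)\in Z$ there is $t\in(0,\delta]$ such that $Z$ contains no point $(h+t,q')$ with $|q'-q|\leq Mt$.

\begin{lemma}\label{Lsa}
Let $Y,Z\subset X$ be compact sets of complexity at most $B$, and let $Y^Z=Z\cap\overline{Y\setminus Z}$. With a constant $c$ depending only on $\nu$, we have:

{\rm (a)} $Y^Z$ is compact, of complexity at most $B^c$, and $\dim Y^Z<\dim Y$ if $Y\neq\emptyset$.

{\rm (b)} $T_M(Y)$ is a union of at most $B^c$ intervals or points, of total length at most $B^c/M$.

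{\rm (c)} If $Z$ is $(M,\delta)$-thin and $\xi=(h,q)\in Y\cap Z$, then
$$
\dist(h,T_M(Y))\leq\delta\qquad\mbox{or}\qquad\dist(\xi,Y^Z)\leq(1+M)\delta .
$$
\end{lemma}

\begin{Proof}
(a) Since $Y$ is closed, $Y^Z=\overline{Y\setminus Z}\setminus(Y\setminus Z)$, and the two facts above apply.

(b) The terminal points are defined by a fixed first order formula, in which $M$ is only a coefficient. So their set and its projection $T=T_M(Y)$ have complexity polynomial in $B$. This bounds the number of intervals.

In a bounded nonempty semi-algebraic subset of $\R$, the midpoint of the leftmost connected component is defined by a first order formula. Applying this choice to one coordinate after the other, we obtain a map $h\mapsto q(h)$ on $T$ such that $(h,q(h))$ is terminal, and whose graph has complexity polynomial in $B$. Being semi-algebraic, this map is $C^1$ outside a finite set. The level sets of each component $q_i$ have polynomial complexity, and all but finitely many of them are finite. Hence
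$$
\int_T|q_i'(h)|\,\dd h=\int_0^{2\pi}\#\{h\in T:q_i(h)=t\}\,\dd t
$$
is bounded by a power of $B$. At an interior point of $T$ where $q$ is differentiable we have $|q'(h)|\geq M$. Otherwise $(h,q(h))\preceq(h+t,q(h+t))$ for small $t>0$, and $(h,q(h))$ would not be terminal. Thus $M\meas T\leq B^c$.

(c) Let $t$ be given by the thinness of $Z$ at $\xi$. Choose $\xi'=(h',q')$ with $h'$ maximal in the compact set $\{\xi'\in Y\cap Z:\xi\preceq\xi',\ h'\leq h+t\}$. By the choice of $t$ we have $h'<h+t$. By maximality and transitivity, $\xi'$ is then a terminal point of $Y\cap Z$. If $\xi'\notin Y^Z$, the sets $Y$ and $Y\cap Z$ coincide near $\xi'$, so that $h'\in T_M(Y)$. Since $|h'-h|\leq\delta$ and $|\xi'-\xi|\leq(1+M)\delta$, the result follows.
\end{Proof}

\subsection{Annuli without resonances}

We take $\nu=2+2d\sigma$ and write $q=(x,y_1,\ldots,y_\sigma)$ with $x\in[0,2\pi]$ and $y_j\in[0,2\pi]^{2d}$. For $m\in\Z^d$ let $\Lambda=\{\ell\in\Z^d:|\ell-m|\leq N\}$ and $V_\Lambda=(V_{\ell-\ell'})_{\ell,\ell'\in\Lambda}$. For $\iota\in\Ic$ we define
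$$
W_{m,\iota}(\xi)=e^{ix}\prod_{j=1}^\sigma\exp(ib_j\kappa V_\Lambda)\,\mathrm{diag}\big(e^{i(a_jh|\ell|^2+y_j\cdot\iota(\ell))}\big)_{\ell\in\Lambda},
$$
and $f_{m,\iota}(\xi)=\dist(1,\spec W_{m,\iota}(\xi))$. Suppose that $N\leq R\leq|m|\leq5R$. On $\Lambda$ we have $||\ell|^2-|m|^2|\leq CRN$ and $|\iota(\ell)|\leq CR$. As $\sum a_j=1$, this gives
\begin{equation}\label{Espeed}
\big\|W_{m,\iota}(\xi')-e^{i(h'-h)|m|^2}W_{m,\iota}(\xi)\big\|\leq CR\big(N|h'-h|+|q'-q|\big).
\end{equation}
In particular $f_{m,\iota}$ is Lipschitz with constant $CR^2$.

\begin{lemma}\label{Lthin}
There is $c$ such that the following holds for large $N$. Let $M\geq N$, $R\geq N^{d+1}M$, $R\leq|m|\leq5R$ and $e^{-N}\leq\delta\leq R^{-3}$. Then $\{\xi\in X:f_{m,\iota}(\xi)\leq\delta\}$ is contained in a compact $(M,\delta)$-thin set $Z(m,\iota)\subset X$ of complexity at most $R^c$. This set depends on $\iota$ only through its restriction to $\{|\ell|\leq6R\}$.
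\end{lemma}

\begin{Proof}
We drop the indices. The matrix $W$ is an entire function of $\xi$, bounded by $e^{CR^2}$ on the ball of $\C^\nu$ of radius $4\pi\sqrt\nu$. By the Cauchy estimates, its Taylor polynomial $\widetilde W$ at the origin of degree $O(R^2)$ satisfies $\|W-\widetilde W\|\leq\delta$ on $X$. Let $Z$ be the set of $\xi\in X$ where the smallest singular value of $\widetilde W(\xi)-1$ is at most $2\delta$. It is compact, and $\{f\leq\delta\}\subset Z\subset\{f\leq3\delta\}$. It is defined by
$$
\exists\, t\leq4\delta^2,\qquad\det\big((\widetilde W(\xi)-1)^*(\widetilde W(\xi)-1)-t\big)=0 .
$$
The determinant is a real polynomial in $(\xi,t)$ of degree $O(N^dR^2)$, which bounds the complexity.

Suppose that thinness fails at $\xi\in Z$. By \eqref{Espeed}, for every $t\in(0,\delta]$ the number $e^{-it|m|^2}$ lies within $CRM\delta$ of an eigenvalue of $W(\xi)$. These numbers fill an arc of length $\delta|m|^2\in[\delta R^2,1]$, and there are at most $CN^d$ eigenvalues. Hence $R\leq CN^dM$, which is false for large $N$.
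\end{Proof}

\noindent{\bf Proof of Proposition \ref{Pres} (ii).} Let $c\geq2$ be admissible in both lemmas, and put $\alpha=c^3+d(\nu+2)$. For $0\leq j\leq\nu+1$ we set
$$
R_j=N^{(\alpha+d+4)^j},\qquad M_j=R_j^{\alpha+3},\qquad Q=R_{\nu+1}^3,\qquad\delta_j=Q^{2j-2\nu-4}.
$$
All these numbers are fixed powers of $N$. We choose $A$ such that $N^{-A}\leq\delta_0/2$; then also $Q\leq N^A$.

{\em The exceptional set.} Consider $\iota\in\Ic$ and $m_1,\ldots,m_{\nu+1}\in\Z^d$ with $R_j\leq|m_j|\leq5R_j$. Since $R_j=R_{j-1}^{d+1}M_{j-1}$, Lemma \ref{Lthin} applies with $(M,R,\delta)=(M_{j-1},R_j,\delta_j)$. It gives sets $Z_j=Z(m_j,\iota)$. Define
$$
Y_0=X,\qquad Y_j=Y_{j-1}^{Z_j}.
$$
By Lemma \ref{Lsa} (a) we have $Y_{\nu+1}=\emptyset$. By induction, $Y_j$ has complexity at most $R_j^{c^2}$, because $R_{j-1}^{c^2}\leq R_j^c$.

The set $Y_j$ depends only on $m_1,\ldots,m_j$ and on the restriction of $\iota$ to $\{|\ell|\leq6R_j\}$. So for $j\leq\nu$ there are at most $R_j^{d(\nu+2)}$ possible sets $Y_j$. Let $\mathcal T_j$ be the union of the corresponding sets $T_{M_j}(Y_j)$. By Lemma \ref{Lsa} (b), it consists of at most $R_j^\alpha$ intervals or points, of total length at most $R_j^{-3}$. We remove all $h$ within distance $1/Q$ of $\mathcal T_0\cup\cdots\cup\mathcal T_\nu$. The measure removed is at most
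$$
\sum_{j=0}^\nu\big(R_j^{-3}+2R_j^\alpha/Q\big)=O(N^{-3}).
$$

{\em The remaining step sizes.} Let $h$ be one of them, and let $K$, $k$, $z$ be given. If $K\leq30R_{\nu+1}$, the annulus $\Ac(k,Q)$ is empty and we take $R=Q$. Otherwise we show that one of the radii $R_1,\ldots,R_{\nu+1}$ has the required property. If not, there are $m_j\in\Z^d$ with $R_j\leq|m_j|\leq5R_j$ and $\mu_N(k+m_j,z)<N^{-A}$, for $1\leq j\leq\nu+1$.

Take $\iota$ and $\zeta$ from \eqref{Ephase}, and define $\xi=(h,x,y_1,\ldots,y_\sigma)\in X$ by
$$
e^{ix}=z^{-1}e^{ih|k|^2},\qquad y_l\equiv a_lh\zeta\pmod{2\pi},\quad 1\leq l\leq\sigma .
$$
Since $\iota$ has integer values, the matrices $z^{-1}U_{k+m_j,N}$ and $W_{m_j,\iota}(\xi)$ differ only through the aliased coefficients of $V$, hence by at most $C/\omega(N)\leq\delta_0/2$. So the single point $\xi$ satisfies $f_{m_j,\iota}(\xi)\leq\delta_0$ for all $j$. We claim that
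\begin{equation}\label{Edist}
\dist(\xi,Y_j)\leq Q\delta_j,\qquad0\leq j\leq\nu+1 .
\end{equation}
This is clear for $j=0$. Let $\xi'=(h',q')\in Y_{j-1}$ with $|\xi-\xi'|\leq Q\delta_{j-1}=\delta_j/Q$. Then
$$
f_{m_j,\iota}(\xi')\leq\delta_0+CR_j^2\delta_j/Q\leq\delta_j,
$$
so that $\xi'\in Y_{j-1}\cap Z_j$. We apply Lemma \ref{Lsa} (c). Its first alternative would give $\dist(h,\mathcal T_{j-1})\leq2\delta_j\leq1/Q$, which has been excluded. Therefore $\dist(\xi,Y_j)\leq(2+M_{j-1})\delta_j\leq Q\delta_j$. This proves \eqref{Edist}, which for $j=\nu+1$ contradicts $Y_{\nu+1}=\emptyset$.
\QED

\section{Proof of Theorem \ref{T2}}\label{S5}

We show that an approximate eigenvector of $U$ is small at $k$, unless its eigenvalue is close to the spectrum of the local problem at $k$.

\subsection{Induction on scales}

\begin{lemma}\label{Lann}
Let $u\in L^2$, $|z|=1$, $F\geq\|(U-z)u\|$, $R\geq1$, $L\geq0$, $0<\eta\leq1$ and $0<P\leq\omega(L)/2$. Assume that
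\begin{equation}\label{Ehyp}
|u_\ell|\leq F+P\sup_{m}\frac{|u_m|}{\omega(L+\eta|\ell-m|)}\qquad\mbox{for all }\ell\in\Ac=\Ac(k,R).
\end{equation}
Then for all $\rho\geq6R$,
$$
\mu_\rho(k,z)|u_k|\leq C\rho^{d/2}\big(F+(1+P)J\big),\qquad\mbox{where}\quad J=\sup_m\frac{|u_m|}{\omega\big(\eta(R+|k-m|)/3\big)}.
$$
\end{lemma}

\begin{Proof}
We first prove that
\begin{equation}\label{Emax}
|u_\ell|\leq2F+\phi(\ell)\quad\mbox{on }\Ac,\qquad\mbox{where}\quad\phi(\ell)=P\sup_{m\notin\Ac}\frac{|u_m|}{\omega(L+\eta|\ell-m|)}.
\end{equation}
Let $D=\sup_{\ell\in\Ac}(|u_\ell|-2F-\phi(\ell))_+$, which is finite. For $\ell,m\in\Ac$, \eqref{Econc} and $P\leq\omega(L)/2$ give
$$
\frac{P|u_m|}{\omega(L+\eta|\ell-m|)}\leq\frac{P(D+2F+\phi(m))}{\omega(L+\eta|\ell-m|)}\leq\frac D2+F+\frac{\phi(\ell)}2 .
$$
For $m\notin\Ac$ the left-hand side is at most $\phi(\ell)$. Thus \eqref{Ehyp} yields $D\leq D/2$, and \eqref{Emax} follows.

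Let $\chi$ be the indicator function of $\Bc(k,3R)$, $v=\chi u$ and $t(m)=||m-k|-3R|$. We have $(U-z)v=\chi(U-z)u+[U,\chi]u$, and $\chi_\ell\neq\chi_m$ implies $|\ell-m|\geq t(m)$. Hence
$$
\sup_\ell|((U-z)v)_\ell|\leq F+\|U\|_\omega\sup_m\frac{|u_m|}{\omega(t(m))}.
$$
For $m\notin\Ac$ we have $t(m)\geq(R+|k-m|)/3$, so that $|u_m|\leq J\omega(\eta t(m))$. For $m\in\Ac$ we use \eqref{Emax} and the inequality $\omega(t(m))\,\omega(\eta|m-m'|)\geq\omega(\eta t(m'))$, and find $|u_m|/\omega(t(m))\leq2F+PJ$. Moreover $\sup|v_m|\leq J\omega(\rho/2)$. By \eqref{Etrunc}, all entries of $(U_{k,\rho}-z)v$ are therefore bounded by $C(F+(1+P)J)$. We conclude with
$\mu_\rho(k,z)|u_k|\leq\mu_\rho(k,z)\|v\|\leq\|(U_{k,\rho}-z)v\|$.
\end{Proof}

Given a large integer $N_0$ and a number $L_0\geq0$, we set
$$
N_{j+1}=N_j^{2A},\qquad\eta_j=3^{-j-1},\qquad L_{j+1}=\eta_{j+1}N_j\qquad(j\geq0).
$$
Note that
\begin{equation}\label{ELj}
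L_j\geq N_{j-1}^{1/2}=N_{j+1}^{1/(8A^2)},\qquad j\geq1 .
\end{equation}
We say that $(\mathrm P_j)$ holds for the radius $\rho$ if, for all $K$, $k\in\Gamma$, $|z|=1$ and $u\in L^2$,
\begin{equation}\tag{$\mathrm P_j$}
\mu_\rho(k,z)|u_k|\leq N_j\,\rho^{d/2}\Big(\|(U-z)u\|+\sup_m\frac{|u_m|}{\omega(L_j+\eta_j|k-m|)}\Big).
\end{equation}

\begin{lemma}\label{Lind}
Assume that $N_0$ is large enough, $\omega(L_0)\geq N_0^{2A}$ and $h\notin\bigcup_{N\geq N_0}\Ec_N$. If $(\mathrm P_0)$ holds for all $\rho\geq N_0$, then for every $j$, $(\mathrm P_j)$ holds for all $\rho\geq N_j$.
\end{lemma}

\begin{Proof}
We have $\omega(L_j)\geq N_{j+1}$ for all $j$, by assumption for $j=0$ and by \eqref{ELj} for $j\geq1$. Suppose that $(\mathrm P_j)$ holds for the radius $N_j$. Given $k$ and $z$, take $R\in[N_j,N_j^A]$ from Proposition \ref{Pres} (ii). Applying $(\mathrm P_j)$ at the points of $\Ac(k,R)$, we obtain \eqref{Ehyp} with $L=L_j$, $\eta=\eta_j$ and
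$$
P=N_j^{A+1+d/2}\leq N_{j+1}/N_j,\qquad F=P\|(U-z)u\| .
$$
Since $6R\leq N_{j+1}$ and $\eta_jR/3\geq L_{j+1}$, Lemma \ref{Lann} gives $(\mathrm P_{j+1})$ for all $\rho\geq N_{j+1}$.
\end{Proof}

\subsection{The first scale}

From now on, and until Section \ref{S8}, $\kappa=h$. No arithmetic condition on $h$ is needed in the next lemma.

\begin{lemma}\label{Lfirst}
There is $A_0=A_0(d)$ such that the following holds for large $\lambda$ and $0<h\leq\lambda^{-A_0}$. For all $K$, $k\in\Gamma$ and $|z|=1$ there is $R\in[\lambda,\lambda^{A_0}]$ such that
$$
|e^{ih|\ell|^2}-z|\geq2C_0h\qquad\mbox{for all }\ell\in\Ac(k,R).
$$
\end{lemma}

\begin{Proof}
Let $D=2d+1$, $A_0=5(D+3)^D$ and $R_j=\lambda^{(D+3)^j}$ for $0\leq j\leq D$. If $K\leq30R_D$, the annulus $\Ac(k,R_D^2)$ is empty. Otherwise, suppose that the inequality fails at points $k+m_j$ with $R_j\leq|m_j|\leq5R_j$, for all $0\leq j\leq D$. Put $v_j=(1,\iota(m_j))\in\Z^D$. By \eqref{Ephase} there is $y\in\R^D$ such that
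$$
\dist\big(y\cdot v_j+h|m_j|^2,2\pi\Z\big)\leq Ch,\qquad 0\leq j\leq D .
$$
The $D+1$ nonzero vectors $v_j$ are linearly dependent. Let $j\geq1$ be the first index such that $v_j$ lies in the span of $v_0,\ldots,v_{j-1}$. Cramer's rule gives integers $n_0,\ldots,n_j$ with
$$
\sum_{i\leq j}n_iv_i=0,\qquad n_j\neq0,\qquad|n_i|\leq CR_{j-1}^DR_j .
$$
The number $\Sigma=\sum_{i\leq j}n_i|m_i|^2$ then satisfies $\dist(h\Sigma,2\pi\Z)\leq ChR_{j-1}^DR_j$. But $h|\Sigma|\leq ChR_D^4\leq1$, so this distance equals $h|\Sigma|$. It follows that
$$
R_j^2\leq|n_j||m_j|^2\leq|\Sigma|+\sum_{i<j}|n_i||m_i|^2\leq CR_{j-1}^{D+2}R_j .
$$
This contradicts $R_j=R_{j-1}^{D+3}$ for large $\lambda$.
\end{Proof}

For small $h$ we choose
$$
\lambda=h^{-\theta/(3A_0)},\qquad L_0=\lambda/3,\qquad N_0=N_0(h)=\Big\lceil\exp\sqrt{g(L_0)\log L_0}\,\Big\rceil .
$$
The function $N_0(h)$ is nonincreasing. Since $g(t)/\log t\to\infty$, we have for every $r$
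\begin{equation}\label{EN0}
N_0^{-1}\leq C_rh^r,\qquad\omega(L_0)^{-1}\leq C_rN_0^{-r}.
\end{equation}
On the annulus given by Lemma \ref{Lfirst}, we use the identity
\begin{equation}\label{Ediag}
(e^{ih|\ell|^2}-z)u_\ell=((U-z)u)_\ell-((U-e^{-ih\Delta})u)_\ell .
\end{equation}
With \eqref{EC0}, it gives \eqref{Ehyp} with $F=h^{-1}\|(U-z)u\|$, $P=1/2$, $L=0$ and $\eta=1$. Let $h<h_0$ with $h_0$ small. Then $6R\leq h^{-\theta/2}$, and Lemma \ref{Lann} and \eqref{EN0} show that
\begin{equation}\label{EP0}
(\mathrm P_0)\mbox{ holds for all }\rho\geq h^{-\theta/2},\mbox{ and in particular for }\rho\geq N_0 .
\end{equation}

We can now define the exceptional set:
$$
\Ec=\{h\in(0,h_0):h\in\Ec_N\mbox{ for some }N\geq N_0(h)\}.
$$
For $\tau\leq h_0$ we have $\meas(\Ec\cap(0,\tau))\leq\sum_{N\geq N_0(\tau)}N^{-2}\leq2/N_0(\tau)$. So $\Ec$ is negligible by \eqref{EN0}. If $g(t)=t^\gamma$, this bound is at most $C\exp(-\tau^{-c})$. For $h\in(0,h_0)\setminus\Ec$, all the hypotheses of Lemma \ref{Lind} hold.

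\subsection{End of the proof}\label{S53}

Let $k,\ell,R$ be as in \eqref{Eloc}, and put
$$
\rho=\lceil R^{\theta/2}\rceil,\qquad N=\max(\lceil R\rceil,N_0).
$$
Let $j$ be the largest index with $N_j\leq\rho$, or $j=0$ if $\rho<N_0$. By Lemma \ref{Lind} and \eqref{EP0}, $(\mathrm P_j)$ holds for the radius $\rho$. We have $N_j\leq N$ and $N_{j+1}\geq N^{\theta/2}$. Using \eqref{ELj} or \eqref{EN0}, we get for every integer $r\geq1$ and all $m$, $z$, $u$
\begin{equation}\label{Equasi}
\mu_\rho(m,z)|u_m|\leq C_rN^A\big(\|(U-z)u\|+N^{-r}\|u\|\big).
\end{equation}

Divide the unit circle into $N^r$ disjoint arcs $I$ of equal length, and let $E_I$ be the corresponding spectral projections of $U$. Fix $I$ and $z\in I$. Since $C_1\rho\leq R^\theta$ for small $h_0$, Proposition \ref{Pres} (i) gives $m\in\{k,\ell\}$ with $\mu_\rho(m,z)\geq N^{-A}$. The vector $u=E_Ie_m$ satisfies $u_m=\|u\|^2$ and $\|(U-z)u\|\leq2\pi N^{-r}\|u\|$. Hence \eqref{Equasi} shows that
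$$
\min\big(\|E_Ie_k\|,\|E_Ie_\ell\|\big)\leq C_rN^{2A-r}.
$$
By the Cauchy--Schwarz inequality, $\sum_I\|E_Ie_m\|\leq N^{r/2}$ for any $m$. Therefore, for all $n$,
$$
|(U^n)_{k\ell}|\leq\sum_I\|E_Ie_k\|\,\|E_Ie_\ell\|\leq2C_rN^{2A-r/2}.
$$
As $N\geq R$ and $r$ is arbitrary, Theorem \ref{T2} is proved.
\QED

\section{Bounds for the numerical solution}\label{S6}

We apply Theorem \ref{T2} with $\theta=\eps/(4p+7)$, and decrease $h_0$ when needed. Let $h\in(0,h_0)\setminus\Ec$, $U=U(h)$ and $T=U^n$ with $n\in\Z$. Note that $V$ is bounded on every $H^s$, uniformly in $K$, by Young's inequality.

Let $\Pi_j$ be the projection on the shell $\{k:j\leq(h^{-1}+|k|)^{1-\theta}<j+1\}$, and write
$$
T=T'+T'',\qquad T'=\sum_{|i-j|\leq1}\Pi_iT\Pi_j .
$$
If $R^{1-\theta}-R'^{\,1-\theta}\geq1$, then $R-R'\geq R^\theta$. So Theorem \ref{T2} applies to all the nonzero entries of $T''$, and
\begin{equation}\label{Efar}
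|T''_{k\ell}|\leq C_r(1+|k|+|\ell|)^{-r}\qquad\mbox{for every }r .
\end{equation}
On the other hand, if $k$ and $\ell$ lie in equal or adjacent shells, then
\begin{equation}\label{Enear}
\big||k|-|\ell|\big|\leq C\big(h^{-1}+\min(|k|,|\ell|)\big)^\theta .
\end{equation}

\noindent{\bf Proof of Theorem \ref{T1} (ii).} Let $\Pi^+$ be the projection on the modes $|k|\geq h^{-1/2}$. For these modes, \eqref{Enear} implies $|\ell|\geq|k|/2$. Hence $\|\Pi^+\Pi_iT\Pi_ju\|_s\leq C_s\|\Pi_ju\|_s$ for $|i-j|\leq1$. With \eqref{Efar}, this gives
\begin{equation}\label{Ehigh}
\|\Pi^+Tu\|_s\leq C_s\|u\|_s .
\end{equation}

For the low modes we use $G=(U-1)/h$, which commutes with $T$, and $G_0=(e^{-ih\Delta}-1)/h$. We have $\|G_0u\|_s\leq\|u\|_{s+2}$, and $G-G_0$ is uniformly bounded on each $H^s$. So for integers $j\geq1$,
$$
\|G^ju\|\leq C_j\|u\|_{2j},\qquad\|(G^j-G_0^j)u\|\leq C_j\|u\|_{2j-2}.
$$
Moreover $|(G_0)_{kk}|\geq|k|^2/2$ when $h|k|^2\leq1$. Since $\|G^jTu\|=\|G^ju\|$, we obtain
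$$
\|(1-\Pi^+)Tu\|_{2j}\leq C_j\big(\|G_0^jTu\|+\|u\|\big)\leq C_j\big(\|u\|_{2j}+\|Tu\|_{2j-2}\big).
$$
Together with \eqref{Ehigh}, this proves \eqref{ESob} for $s=2j$ by induction on $j$. The general case follows by interpolation.
\QED

The same decomposition bounds the commutators with $H$.

\begin{lemma}\label{Lad}
For every integer $M\geq1$, $\ \|\ad_H^M(T)u\|\leq C_Mh^{-2\theta M}\|u\|_{(1+\theta)M}$.
\end{lemma}

\begin{Proof}
Let $w$ be the diagonal operator with entries $w_k=(h^{-1}+|k|)^\theta(h^{-\theta}+|k|)$. Say that an operator $Y$ has order $j$ if $\|w^sYu\|\leq C_s\|w^{s+j}u\|$ for all $s\geq0$.

By \eqref{Enear}, on equal or adjacent shells we have $w_k\leq Cw_\ell$ and $||k|^2-|\ell|^2|\leq Cw_\ell$. In a commutator with a block of $T'$ we may subtract a constant from $\Delta$. Hence $\ad_\Delta^j(T')$ has order $j$, and by \eqref{Efar} so does $\ad_\Delta^j(T)$. Next,
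$$
w_{k+m}\leq(1+|m|)^2w_k,\qquad\big||k+m|^2-|k|^2\big|\leq2(1+|m|)^2w_k,
$$
so $\ad_\Delta^j(V)$ has order $j$ by Young's inequality. By the Leibniz rule, $\ad_H^M(T)$ is a linear combination of products of such operators, of total order at most $M$. Finally $w_k\leq h^{-2\theta}(1+|k|)^{1+\theta}$.
\end{Proof}

\section{Modified energy}\label{S7}

The norms $\|u\|+\|H^ju\|$ and $\|u\|_{2j}$ are equivalent, uniformly in $K$. By interpolation,
\begin{equation}\label{Eflow}
\|e^{itH}u\|_s\leq C_s\|u\|_s,\qquad t\in\R,\ s\geq0 .
\end{equation}
We also need a local error bound. It is classical (see \cite{JL,Tha}); we recall a proof to make the uniformity in $K$ clear.

\begin{lemma}\label{Llocal}
For $0<h\leq1$ and $0\leq\beta\leq p$, $\ \|(U(h)-e^{ihH})u\|\leq Ch^{1+\beta}\|u\|_{1+\beta}$.
\end{lemma}

\begin{Proof}
Let $V(t)=e^{it\Delta}Ve^{-it\Delta}$. Since $||k+m|^2-|k|^2|\leq|m|(2|k|+|m|)$, its $j$-th derivative is bounded from $H^{s+j}$ to $H^s$, uniformly in $t$ and $K$. The operator $e^{ih\Delta}U(h)$ is a product of factors $\exp(ib_jhV(c_jh))$ with real constants $c_j$. The operator $Y(h)=e^{ih\Delta}e^{ihH}$ solves $Y'=iV(h)Y$. Applied to a smooth $u$, both have a $(p+1)$-th derivative in $h$ bounded in $L^2$ by $C\|u\|_{p+1}$. Their Taylor polynomials of degree $p$ agree by the order conditions. This proves the case $\beta=p$. The other cases follow by interpolation with the bound $\|(U(h)-e^{ihH})u\|\leq Ch\|u\|$.
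\end{Proof}

\begin{proposition}\label{Pcomm}
For $0\leq\beta\leq p$ and $n\in\Z$, $\ \|[H,U^n]u\|\leq Ch^\beta\|u\|_{1+\beta+\eps}$.
\end{proposition}

\begin{Proof}
Let $T=U^n$. If $u$ is supported in $|k|>h^{4\theta-1}$, Lemma \ref{Lad} with $M=1$ gives
$$
\|[H,T]u\|\leq Ch^{-2\theta+(1-4\theta)(\beta+\eps-\theta)}\|u\|_{1+\beta+\eps}.
$$
The exponent of $h$ is at least $\beta+\eps-(4p+7)\theta=\beta$.

It remains to consider $u$ supported in $|k|\leq h^{4\theta-1}$. Fix an integer $M\geq(p+1)/\theta$ and a function $\chi\in C_c^\infty(-\pi,\pi)$ equal to $1$ near $0$. Then
$$
x=\psi_1(x)(e^{ix}-1)+\psi_2(x)x^M,\qquad\psi_1(x)=\frac{x\chi(x)}{e^{ix}-1},\quad\psi_2(x)=\frac{1-\chi(x)}{x^{M-1}}.
$$
Both $\psi_j$ belong to $H^1(\R)$, so $\psi_j(x)=\int e^{itx}\phi_j(t)\,\dd t$ with $\phi_j\in L^1(\R)$. Put
$$
T_1=e^{ihH}Te^{-ihH}-T,\qquad T_2=h^M\ad_H^M(T).
$$
Comparing matrix elements in an eigenbasis of $H$, we find
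$$
h[H,T]u=\sum_{j=1}^2\int_\R\phi_j(t)\,e^{ithH}T_je^{-ithH}u\,\dd t .
$$
As $U$ commutes with $T$, we have $T_1=[e^{ihH}-U,T]e^{-ihH}$. We bound $T_1$ by Lemma \ref{Llocal} and \eqref{ESob}, and $T_2$ by Lemma \ref{Lad}. With \eqref{Eflow} this gives
$$
\|[H,T]u\|\leq Ch^p\|u\|_{p+1}+Ch^{M-1-2\theta M}\|u\|_{(1+\theta)M}.
$$
Because of the support of $u$, the first term is at most $Ch^\beta\|u\|_{1+\beta}$. Since $(1-4\theta)(1+\theta)\leq1-3\theta$, the second is at most $Ch^{\theta M-1}\|u\|\leq Ch^p\|u\|$.
\end{Proof}

\noindent{\bf Proof of Theorem \ref{T1} (i).} Consider the averages
$$
H_J=\frac1J\sum_{n=0}^{J-1}U^{-n}HU^n=H+\frac1J\sum_{n=0}^{J-1}U^{-n}[H,U^n].
$$
By Proposition \ref{Pcomm}, the operators $H_J-H$ are uniformly bounded from $H^{1+\eps}$ to $L^2$. A subsequence converges in the weak operator topology. We denote its limit by $\overline H-H$. It is symmetric, and
\begin{equation}\label{EHbar}
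\|(\overline H-H)u\|\leq Ch^\beta\|u\|_{1+\beta+\eps},\qquad0\leq\beta\leq p .
\end{equation}
As $1+\eps<2$, the Kato--Rellich theorem shows that $\overline H$ is self-adjoint with domain $H^2$, and bounded below. In particular its resolvent is compact. For $u\in H^2$ we have
$$
(U^{-1}H_JU-H_J)u=J^{-1}(U^{-J}HU^J-H)u\longrightarrow0,
$$
so $\overline H$ commutes with $U$. Hence there is an orthonormal basis $(\varphi_j)$ of $L^2$ with $\overline H\varphi_j=\alpha_j\varphi_j$ and $U\varphi_j=z_j\varphi_j$.

Choose $\lambda_j\in\R$ with $e^{ih\lambda_j}=z_j$ and $|\lambda_j-\alpha_j|\leq\pi/h$, and define $S(h)\varphi_j=\lambda_j\varphi_j$. This operator is a bounded symmetric perturbation of $\overline H$. So it is self-adjoint on $H^2$ with compact resolvent, and $U=\exp(ihS(h))$. Since $h|\lambda_j-\alpha_j|\leq\frac\pi2|z_j-e^{ih\alpha_j}|$, Duhamel's formula gives
\begin{align*}
\|(S(h)-\overline H)u\|&\leq\frac\pi{2h}\|(U-e^{ih\overline H})u\|\\
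&\leq\frac\pi{2h}\|(U-e^{ihH})u\|+\frac\pi2\sup_{0\leq t\leq h}\|(\overline H-H)e^{itH}u\| .
\end{align*}
Now \eqref{ES} follows from Lemma \ref{Llocal}, \eqref{Eflow} and \eqref{EHbar}.
\QED

\noindent{\bf Proof of Corollary \ref{C1}.} The form domain of $S(h)$ is $H^1$, and $U$ is a function of $S(h)$. This proves the first assertion. Let $s=(1+\beta+\eps)/2$. By \eqref{ES} and symmetry, $S(h)-H$ has norm $O(h^\beta)$ from $H^{2s}$ to $L^2$ and from $L^2$ to $H^{-2s}$. By interpolation,
$$
\big|\langle u|S(h)|u\rangle-\langle u|H|u\rangle\big|\leq Ch^\beta\|u\|_s^2 .
$$
We apply this to $u^0$ and $u^n$, and use \eqref{ESob}.
\QED

\section{The kicked rotor in any dimension}\label{S8}

The smallness of $h$ entered the induction only at the first scale. It can be replaced by the smallness of the kick.

\begin{theorem}\label{T3}
Let $d\geq1$ and $V\in C^\infty(\T^d,\R)$. There are $\kappa_0,c,C>0$ such that for every $\kappa\in(0,\kappa_0)$, and all $h\in(0,2\pi)$ outside a set of measure at most $C\kappa^c$, the operator $U=\exp(i\kappa V)\exp(-ih\Delta)$ on $L^2(\T^d)$ has pure point spectrum, and
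$$
\sup_{n\in\Z}\|U^n\|_{H^s\to H^s}<\infty\qquad\mbox{for all }s\geq0 .
$$
\end{theorem}

\begin{Proof}
We have $\mu_\rho(k,z)\leq|e^{ih|k|^2}-z|+C\kappa$. With \eqref{Ediag} and \eqref{EC0}, this gives a constant $C_2$ such that for all $\rho\geq1$
$$
\mu_\rho(k,z)|u_k|\leq\|(U-z)u\|+C_2\kappa\sup_m\frac{|u_m|}{\omega(|k-m|)}.
$$
Define $L_0$ by $\omega(L_0)=1/(C_2\kappa)$, and let $N_0=\lfloor\omega(L_0)^{1/(2A)}\rfloor$. As $\omega$ is submultiplicative, $(\mathrm P_0)$ holds for all $\rho\geq1$. For small $\kappa$, Lemma \ref{Lind} therefore applies to all $h$ outside $\bigcup_{N\geq N_0}\Ec_N$. This set has measure at most $2/N_0\leq C\kappa^{1/(2A)}$.

We repeat Section \ref{S53} with $\theta=1/4$ and $R=1+\max(|k|,|\ell|)$. For large $R$ the index $j$ is at least $1$, so only \eqref{ELj} is needed, and we obtain \eqref{Eloc}. For the finitely many other pairs $(k,\ell)$, \eqref{Eloc} is trivial if $C_r$ is allowed to depend on $\kappa$. We then decompose $U^n=T'+T''$ as in Section \ref{S6}, with $h^{-1}$ replaced by $1$ in the definition of the shells. The weight $1+|k|$ now varies by a bounded factor on adjacent shells. So $T'$ and $T''$ are bounded on $H^s$, uniformly in $n$.

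In particular the orbit of a smooth function is relatively compact in $L^2$. By the RAGE theorem, such a function lies in the closed span of the eigenvectors of $U$. Smooth functions are dense, so the spectrum is pure point.
\end{Proof}

Two questions remain open. The set $\Ec$ in Theorem \ref{T1} is not explicit: it depends on $V$ and on the method, and the proof does not decide whether a given step size belongs to it. We also do not know whether, for $d\geq2$, the bound \eqref{ESob} holds for almost every small $h$ if the constant is allowed to depend on $h$.

\end{document}
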